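# The order of the exponent in the Erdős–Lovász problem on maximal intersecting families

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $m(k)$ be the maximum size of an intersecting $k$-uniform family with covering number $k$. We prove that $m(k)=k^k\exp(-\Theta(\sqrt{k\log\log k}))$. Both the upper and the lower bound are new.

## 1. Introduction

The covering number $\tau(\mathcal F)$ is the least size of a set meeting every member of $\mathcal F$. Let $m(k)$ be the maximum size of an intersecting family of $k$-sets with $\tau=k$.

Erdős and Lovász [EL] proved in 1975 that $\lfloor (e-1)k!\rfloor\le m(k)\le k^k$. Frankl, Ota and Tokushige [FOT] raised the lower bound to about $(k/2)^k$. The upper bound was improved by Tuza [T], Arman and Retter [AR], Frankl [F] and Zakharov [Z]. The best previous bounds are
$$k^k\exp\big(-50\sqrt{k\log k}\big)\le m(k)\le k^k\exp\big(-k^{1/2+o(1)}\big).$$
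The upper bound is Zakharov's. The lower bound is due to Frankl, Wang, Yang and Zhang [FWYZ], who also note that optimizing Zakharov's proof leaves a factor of order $\sqrt{\log k}$ between the two exponents.

We close this gap. The true order is neither $\sqrt k$ nor $\sqrt{k\log k}$.

**Theorem 1.** *There are absolute constants $c,C>0$ such that, for all large $k$,*
$$k^k\exp\big(-C\sqrt{k\log\log k}\big)\le m(k)\le k^k\exp\big(-c\sqrt{k\log\log k}\big).$$

Lin, Frankl and Wu [LFW] studied the maximum $m(k,k)$ of $|\mathcal F||\mathcal G|$ over cross-intersecting $k$-uniform families with covering number $k$. They proved that $m(k,k)=(k^{k-1}+k-1)^2$ for large $k$, and observed that $m(k,k)/m(k)^2\to\infty$. By Theorem 1, this ratio is $\exp(\Theta(\sqrt{k\log\log k}))$.

### Signals

Both bounds go through the same auxiliary problem. A *signal* is a triple $(c,H,D)$, where $c$ is a *player*, $H$ is a set of points, and $D$ is a set of players, called the *list*. Its *cost* is $|H|+|D|$. It *avoids* $W$ if $H\cap W=\emptyset$. Two signals $(c,H,D)$ and $(c',H',D')$ are *compatible* if
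$$H\cap H'\ne\emptyset,\qquad\text{or}\qquad c\in D',\qquad\text{or}\qquad c'\in D.$$
One should picture each player as owning a block of almost $k$ points. The signal stands for an edge made of the block of $c$, the set $H$, and one point from the block of each listed player. The construction in [FWYZ] also has this shape. We show that compatible signals able to avoid any given $k$ points need cost of order $\sqrt{k\log\log k}$, and that this cost suffices.

### Tools

Logarithms are natural unless a base is shown, and $k$ is always large. A random set $T$ is *$\kappa$-spread* if $\Pr(Y\subseteq T)\le\kappa^{-|Y|}$ for all $Y$. Besides Hall's theorem, the minimax theorem and standard tail bounds, we use two results.

**Spread lemma** ([FKNP], sharpening [ALWZ]). *There is an absolute constant $K$ such that the following holds. Let $T$ be a $\kappa$-spread random subset of a finite set, with $|T|\le s$, $s\ge2$ and $\kappa\ge K\log s$. Then a binomial random set of density $K\kappa^{-1}\log s$ contains a member of the support of $T$ with probability at least $1/2$.*

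**Gaussian isoperimetry** (Borell [B]; Sudakov and Tsirelson). *Let $\gamma$ be standard Gaussian measure on $\mathbb R^d$ and $\Phi$ the normal distribution function. The $\rho$-neighbourhood of a set of measure $\Phi(a)$ has measure at least $\Phi(a+\rho)$.*

Since $\Phi(-a-\rho)\le e^{-\rho^2/2}\Phi(-a)$ for $a\ge0$, it follows that
$$\gamma\{z:B(z,\rho)\subseteq U\}\le e^{-\rho^2/2}\gamma(U)\qquad\text{if }\gamma(U)\le1/2. \tag{1}$$

## 2. The upper bound

**Proposition 2.** *Let $t$ be large. Let $\mathcal S$ be a finite set of signals with at most $t^2$ players and with $|H|,|D|\le s$, any two of which (equal or not) are compatible. Suppose that for every set $W$ of at most $t$ points and every set $J$ of at most $t$ players, some signal in $\mathcal S$ avoids $W$ and has its player outside $J$. Then $s>\frac1{10}\sqrt{t\log\log t}$.*

*Proof.* Otherwise we may assume $s=\lfloor\frac1{10}\sqrt{t\log\log t}\rfloor$. Put
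$$I=\lfloor\tfrac13\log_2\log t\rfloor,\qquad r=\lfloor t/s\rfloor,\qquad \kappa_i=\exp\big(2^i\sqrt{\log t}\big)\quad(1\le i\le I).$$
Then $r\ge16s/I$ and $\kappa_i=t^{o(1)}$.

**Step 1: kernels.** We use a variant of spread approximation [KZ]. Call $(c,K)$ a *$\kappa$-kernel* if there is a random signal $(c,H,D)\in\mathcal S$ with $H\supseteq K$ and
$$\Pr(Y\subseteq H\setminus K)\le\Big(\frac{s-|K|}{\kappa s}\Big)^{|Y|}\qquad\text{for all nonempty }Y.$$
It is *minimal* if no proper subset of $K$ forms a $\kappa$-kernel with $c$.

We claim that, for any $c$, any set $K$ and any $a\ge0$, the number of minimal $\kappa$-kernels $(c,K')$ with $K'\supseteq K$ and $|K'\setminus K|=a$ is at most
$$(\kappa s)^a/a!\le e^s\kappa^a. \tag{2}$$
This is clear for $a=0$. Suppose the first bound fails for some least $a\ge1$, and choose such a $K'$ uniformly. By the minimality of $a$, we have $\Pr(Y\subseteq K'\setminus K)\le(a/\kappa s)^{|Y|}$. Now sample $H$ from the distribution attached to $K'$. Summing over the ways to split $Y$ between $K'\setminus K$ and $H\setminus K'$ gives
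$$\Pr(Y\subseteq H\setminus K)\le\Big(\frac a{\kappa s}+\frac{s-|K|-a}{\kappa s}\Big)^{|Y|}.$$
So $(c,K)$ is a $\kappa$-kernel, contradicting the minimality of $K'$. This proves (2).

**Step 2: choosing a scale.** For any signal $(c,H,D)$, the pair $(c,H)$ is a $\kappa_I$-kernel. Also, every $\kappa_i$-kernel is a $\kappa_{i-1}$-kernel. Hence there is a chain
$$H\supseteq K_I\supseteq\dots\supseteq K_1\supseteq K_0=\emptyset$$
in which $(c,K_i)$ is a minimal $\kappa_i$-kernel for each $i\ge1$. Put $a_i=|K_i\setminus K_{i-1}|$. Since $\sum_i\sum_{j\le i}2^{j-i}a_j\le2s$, some $i$ satisfies
$$\prod_{j\le i}\kappa_j^{a_j}\le\kappa_i^{2s/I}.$$
Put $(c,K_i)$ into a family $\mathcal K_i$, and do this for every signal. By (2),
$$|\mathcal K_i|\le t^2(s+1)^Ie^{sI}\kappa_i^{2s/I}\le\kappa_i^{3s/I}.$$

**Step 3: kernels that are often missed.** A signal $(c',H',D')$ *misses* $(c,K)$ if $H'\cap K=\emptyset$ and $c\notin D'$. Given any $r$ signals, apply the hypothesis to the union of their point sets and the union of their lists. It shows that all $r$ signals miss a common member of $\bigcup_i\mathcal K_i$.

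Consequently, for any distribution on $\mathcal S$, some member of some $\mathcal K_i$ is missed with probability at least $\kappa_i^{-1/4}$. Otherwise $r$ independent samples would give $1\le\sum_i\kappa_i^{3s/I-r/4}<1$.

Apply the minimax theorem, with payoff $\kappa_i^{1/4}$ when a member of $\mathcal K_i$ is missed and $0$ otherwise. Condition the resulting distribution on each value of $i$ that occurs, and approximate by long finite sequences. We obtain sequences $\Sigma_i$ of members of $\mathcal K_i$ such that
$$\text{every signal misses at least a fraction }\tfrac12\kappa_i^{-1/4}\text{ of }\Sigma_i\text{, for some }i. \tag{3}$$

**Step 4: extending the kernels.** Fix $i$. Write $\kappa=\kappa_i$ and $n=|\Sigma_i|$, where $n$ is as large as we wish. Mark each point independently with probability $\kappa^{-1/2}$, keeping the marks hidden.

Go through the entries $(c,K)$ of $\Sigma_i$, trying to extend each to a signal $(c,H,D)$ with $H\supseteq K$. Call $H\setminus K$ the *petal*. A point becomes *heavy*, and its mark is revealed, as soon as it lies in $\Delta=\lceil n\kappa^{-1/3}/s\rceil$ chosen petals. For each entry, choose the first extension whose petal has no heavy unmarked point. Skip the entry if there is none.

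An entry is not skipped if one of its possible petals is entirely marked. The marked set can be coupled to contain $\lfloor\kappa^{1/3}\rfloor$ independent sets of the density in the spread lemma. So each entry is skipped with probability at most $t^{-2}$.

Let $U_i$ be the set of heavy marked points. At most $s^2\kappa^{1/3}$ points become heavy, and whether a point becomes heavy is independent of its own mark. Hence $\mathbb E|U_i|\le s^2\kappa^{-1/6}=o(t/I)$.

Fix an outcome with $|U_i|\le t/I$ and at most $n/t$ skipped entries. Every point outside $U_i$ lies in at most $\Delta$ chosen petals. Let $J_i$ be the set of players on more than $nsI/t$ of the chosen lists. Then $|J_i|\le t/I$.

**Step 5: the contradiction.** Take a signal $(c',H',D')$ that avoids $\bigcup U_i$ and has $c'\notin\bigcup J_i$. Choose $i$ by (3). Of the at least $n\kappa^{-1/4}/2$ entries of $\Sigma_i$ that it misses:

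- at most $n/t$ were skipped;
- at most $s\Delta\le2n\kappa^{-1/3}$ have a petal meeting $H'$;
- at most $nsI/t$ have $c'$ on their list.

Since $\kappa\to\infty$ and $\kappa=t^{o(1)}$, some entry remains. Its extension is incompatible with $(c',H',D')$. ∎

### Proof of the upper bound in Theorem 1

Let $\delta=\lfloor\sqrt{k\log\log k}/300\rfloor$ and $\lambda=ke^{-\delta/k}$. Suppose that $\mathcal F$ is intersecting and $k$-uniform, with $\tau(\mathcal F)=k$ and $|\mathcal F|\ge k^ke^{-\delta/2}$.

Write $\mathcal F(S)=\{F\setminus S:S\subseteq F\in\mathcal F\}$. Repeatedly branching on an edge disjoint from the current set gives $|\mathcal F(S)|\le k^{k-|S|}$, as in [EL]. So a set $S$ maximizing $|\mathcal F(S)|\lambda^{|S|}$ has $|S|\le k/2$. By maximality, a uniform $T\in\mathcal F(S)$ is $\lambda$-spread.

Let $\mathcal A$ be the family of edges disjoint from $S$. Then $\tau(\mathcal A)\ge k/2$, and $T$ meets every $A\in\mathcal A$. Moreover,
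$$\mathbb E(|T\cap A|-1)\le k/\lambda-1=(1+o(1))\delta/k. \tag{4}$$

We first cluster the edges, following [F, Z]. If $A,A'\in\mathcal A$ and $|A\cap A'|=xk$, then spreadness gives
$$1\le xk/\lambda+(1-x)^2k^2/\lambda^2.$$
Thus $x(1-x)\le2\delta/k$, so $|A\cap A'|\le3\delta$ or $|A\cap A'|\ge k-3\delta$. The second alternative is therefore an equivalence relation. Call its classes *clusters*, and choose a representative $R_c$ of each cluster $c$.

*Each cluster has a common point.* Otherwise, for each $x\in R_c$, choose an edge $A_x\not\ni x$ in the cluster. Then $T$ either has two points in $R_c$, or contains some $x\in R_c$ together with a point of $A_x\setminus R_c$. The first event has probability $o(1)$ by (4). The second has probability at most $3\delta k/\lambda^2=o(1)$. This is impossible.

*Any $m$ representatives have a union of size at least $m(k-7\delta)$.* We use induction on $m$. Set one representative aside. By induction, every nonempty subfamily of the others has a member sharing at most $14\delta$ points with the rest of that subfamily. So the others can be ordered as $R_1,\dots,R_{m-1}$ with $o_i\le14\delta$, where $o_i$ counts the *old* points of $R_i$, meaning those in earlier sets.

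Go through these sets in order. If $R_i$ contains no previously selected point, call $i$ *active* and select the least point of $T\cap R_i$. Each $i$ is active with probability at least $1-o_i/\lambda=1-o(1)$. Let $N$ count the selections of old points. Each such point lies in an earlier set that already contains a selected point. Hence $N\le\sum_i(|T\cap R_i|-1)$.

The resulting sequence $Y$ has probability $P(Y)\le\lambda^{-|Y|}$. Let $P'$ be the law of the process that instead selects a random point of each active $R_i$, giving weight $1/2$ to old points and $1$ to the others. Relative entropy is nonnegative, so
$$0\le\mathbb E\log\frac{P(Y)}{P'(Y)}\le(\log2)\,\mathbb EN+\mathbb E\sum_{i\text{ active}}\Big(\frac\delta k-\frac{o_i}{2k}\Big).$$
With (4), this gives $\sum o_i\le4\delta m$. The representative set aside shares at most $3\delta m$ points with the others. This completes the induction.

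By Hall's theorem there are pairwise disjoint sets $Z_c\subseteq R_c$ of size $k-7\delta$. The set $T$ meets each $Z_c$ with probability $1-o(1)$, so there are at most $2k$ clusters. To an edge $A$ in cluster $c$, attach the signal
$$\big(c,\ A\setminus Z_c,\ \{c':A\cap Z_{c'}\ne\emptyset\}\big).$$
These signals are compatible because $\mathcal A$ is intersecting. Their point sets and lists have size at most $10\delta+1$.

Let $t=\lfloor k/5\rfloor$. Given $W$ and $J$ of size at most $t$, add to $W$ a common point of each cluster in $J$. Some edge of $\mathcal A$ avoids the resulting set, since $\tau(\mathcal A)>2t$. Proposition 2 now gives $10\delta+1>\frac1{10}\sqrt{t\log\log t}$, which is false. ∎

## 3. A geometric lemma

The next lemma will let a single point of a signal deal with all but one part of a set that has been divided into many parts. The use of nearly orthogonal vectors is inspired by the Ruzsa–Szemerédi graphs of Fischer et al. [FLN].

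**Lemma 3.** *There is a positive integer $C_0$ such that the following holds for every large power of two $u$. There are powers of two $b$ and $A$, maps $h_1,\dots,h_A:[ub]\to[b]$, and a multiset $\mathcal X$ of subsets of $[ub]$, with $ub,A,|\mathcal X|\le u^{C_0}$, such that:*

1. *Each element of $[ub]$ lies in at most $A$ members of $\mathcal X$.*
2. *For every $\mathcal W\subseteq\mathcal X$, all but at most $|\mathcal W|/u$ of the maps are good for $\mathcal W$. Here a map is **good** if, for each of its fibres, some member of $\mathcal X\setminus\mathcal W$ contains all but at most one element of that fibre.*

*Proof.* Put $b=u^{400}$ and $\lambda=\sqrt{2\log u}$. Let $d=\lceil C\log u\rceil$ for a large constant $C$. Random sign vectors provide unit vectors $v_j\in\mathbb R^d$, $j\in[ub]$, with pairwise inner products at most $1/100$.

Take independent standard Gaussian vectors $z_1,\dots,z_b$. With probability at least $1/2$, all of them have norm at most $2\sqrt d$, and every $j$ has some $y$ with $\langle z_y,v_j\rangle\ge19\lambda$. For the latter, note that $\Phi(-19\lambda)\ge u^{-362}$. Condition on this event, and let $h(j)$ be the first such $y$. This defines a random map $h$.

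Tile $\mathbb R^d$ by cubes of diameter $\lambda$. Keep the cubes meeting $B(0,2\sqrt d+22\lambda)$, and let $\nu$ be their number. The side length is bounded below by a positive constant, so a volume comparison gives $\nu=e^{O(d)}=u^{O(1)}$. For each kept cube $Q$, let
$$x_Q=\{j:\langle z,v_j\rangle\ge2\lambda\text{ for all }z\in Q\}.$$

Suppose $Q$ contains a point $z'\in B(z_y,22\lambda)$. Every $j\in h^{-1}(y)\setminus x_Q$ then satisfies $\langle z_y-z',v_j\rangle>16\lambda$. Two such elements would give $32\lambda<22\lambda\sqrt{2.02}$, which is false. So $x_Q$ contains all but at most one element of $h^{-1}(y)$.

Let $U$ be a union of kept cubes. Say that $h$ is *trapped* by $U$ if $B(z_y,22\lambda)\subseteq U$ for some $y$. This has probability at most $2\gamma(U)$. Indeed, the bound is trivial if $\gamma(U)>1/2$, and otherwise (1) bounds the probability by $2bu^{-484}\gamma(U)$.

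Let $A$ be the least power of two with $A\ge6u\nu^2$, and take $A$ independent copies of $h$. By the exponential moment bound, more than $4A\gamma(U)+2\nu$ of them are trapped by $U$ with probability at most $e^{-2\nu}$. There are $2^\nu$ choices of $U$, so we can fix maps for which this never happens.

Let $\mathcal X$ contain $\lceil4uA\gamma(Q)\rceil+2u\nu$ copies of each $x_Q$. The cubes with $j\in x_Q$ have total measure at most $\Phi(-2\lambda)\le u^{-4}$. So $j$ lies in at most $4Au^{-3}+3u\nu^2\le A$ members, proving the first property.

Given $\mathcal W$, let $U$ be the union of the cubes all of whose copies lie in $\mathcal W$. A map not trapped by $U$ is good. If $U$ is empty, no map is trapped. Otherwise $|\mathcal W|\ge u(4A\gamma(U)+2\nu)$, proving the second property. ∎

## 4. Cheap compatible signals

For the rest of the paper, let $I=\lceil\log\log k\rceil$. Choose powers of two $p$ and $q$ with
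$$\log^2k\le p<2\log^2k,\qquad k\le Iq^8<256k.$$
Let $M=p^\mu$ be the largest power of $p$ with $M^{10C_0}\le q$. Put $s=q^4$ and $n=sM$. Then
$$k\le Is^2,\qquad Is=O\big(\sqrt{k\log\log k}\big),\qquad M=k^{\Omega(1)},\qquad\mu<p.$$

**Proposition 4.** *There is a set $X$ of at most $k^{1.1}$ points with the following property. Take $n$ left players and $n$ right players. For every $W\subseteq X$ with $|W|\le k$, one can give signals avoiding $W$ to all but at most $n/p$ players on each side, at total cost $O(nIs)$. Every signal given to a left player is compatible with every signal given to a right player, even when they are given for different sets $W$.*

Points of $W$ are called *blocked*. A player builds its signal by *taking* unblocked points and *listing* opposite players.

The construction has a main rule and two backups. The main rule (§4.1) is cheap, but fails with a small probability. The backups (§§4.2–4.3) cost more by a power of $p$, and are used rarely enough to be affordable.

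### 4.1 The main rule

**Lemma 5.** *Suppose each side has $q^2$ bins of $M$ players. There is a rule, using a ground set of at most $q^4M^2$ points, with the following properties. Given a blocked set, each player either **fails** against an opposite bin or **answers** it by taking points and listing players. If $wq^4$ points are blocked, then:*

1. *A uniform player on a given side fails against a uniform opposite bin with probability at most $2wp^{-30}$.*
2. *The average cost to a player of all its answers together is $O(q^2(I+w))$.*

*Moreover, two players who answer each other's bins have compatible signals, whatever their two blocked sets are.*

*Proof.* **Atoms.** Put $N_0=M$. Let $u_t$ be the largest power of two with $u_t^{3C_0}\le N_t$, and put $N_{t+1}=N_t/u_t$. Stop at the first $T$ with $u_T<p^{30}$. Each step reduces $\log N_t$ by a constant factor. So $T=O(I)$, and also $\log N_T=O(I)$.

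For $t<T$, take $b_t,A_t,\mathcal X_t$ from Lemma 3 with $u=u_t$. Cut $[N_t]$ into intervals of length $u_tb_t$, called *chunks*. Cut $[N_{t+1}]$ into equally many intervals of length $b_t$. A *seed* $\sigma_t\in\mathbb Z_{A_t}$ defines a map $[N_t]\to[N_{t+1}]$, by applying $h_{\sigma_t}$ from each chunk to the corresponding interval.

Elements of $[N_t]$ are *$t$-atoms*, and the *children* of an atom are its preimages. Identify each bin with $[N_0]$. Once the seeds are fixed, each player has a $t$-atom for every $t\le T$.

At each of the levels $0,\dots,t$, the chunks refine the partition into $u_t^{2C_0}$ equal intervals. This has two consequences, for any seeds.

- **(a)** The players whose $t$-atom lies in a given chunk form at most a fraction $1/(u_tA_t)$ of their bin.
- **(b)** Each of the $p^{30}$ equal intervals of $[N_T]$ receives the same number of players.

**Points.** The product $\prod A_t$ is a power of two, at most $M^{C_0}$. So we may index the bins on each side by $\prod_t\mathbb Z_{A_t}\times\mathbb Z_{A'}$ for some $A'$. A pair $\beta,\beta'$ of opposite bins uses the seeds $\sigma_t=\beta_t+\beta'_t$ in both bins. A *$t$-line* is a set of $A_t$ bins differing only in coordinate $t$. We create two kinds of points.

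- In each pair of opposite bins, each of the two bins gets its own binary tree on the dyadic intervals of $[N_T]$. There is one point for each vertex, and there are $I$ further *spare* points for each leaf.
- For each bin $\beta$, each $t<T$, each $t$-line of opposite bins and each chunk of $[N_t]$, we make a copy of $\mathcal X_t$ on that chunk. Its members are points.

The $A_t$ pairs formed by $\beta$ and the bins of a $t$-line share these copies. They give each player of $\beta$ the same $t$-atom, and they use each value of $\sigma_t$ once. There are at most $q^4M^2$ points in all.

**Failure.** Consider a player $i\in\beta$, an opposite bin $\beta'$, and the points belonging to this pair. The *path* of $i$ goes from the root to its $T$-atom in the tree of $\beta$. The player fails in any of these cases:

- a point of its path at depth at least $30\log_2p$ is blocked, or a spare point of its leaf is blocked;
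- for some $t$, the copy of $\mathcal X_t$ on its own chunk has a blocked point;
- for some $t$ and some chunk of $\beta'$, the map $h_{\sigma_t}$ is not good for the blocked part of the copy on that chunk.

Use (b), (a) and Lemma 3 for the three cases, respectively. They bound the failure probability by $2p^{-30}q^{-4}$ times the number of blocked points, as required.

**Answers.** If $i$ does not fail, it first takes:

- the unblocked points of its path;
- all spare points of its leaf;
- for each $t<T$, all points containing its $t$-atom in the copy on its own chunk.

The last item costs at most $A_t$ for a whole $t$-line. So these points cost $O(Iq^2)$ over all opposite bins.

Let $\ell$ be the greatest depth of a blocked point on the path of $i$, with $\ell=-1$ if there is none. In the tree of $\beta'$, the player takes the highest unblocked point of depth greater than $\ell$ on each root-to-leaf path. If a path has no such point, it takes an unblocked spare point of the leaf. If that is also impossible, the leaf becomes a *pending* $T$-atom.

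Now let $t=T-1,\dots,0$ in turn. For each pending $(t+1)$-atom of $\beta'$, the player takes an unblocked point containing all but at most one of its children. Such a point exists because $h_{\sigma_t}$ is good. The omitted child, if there is one, becomes pending. Finally, the player lists the pending $0$-atoms.

Suppose $w'$ points of the tree of $\beta'$, including spare points, are blocked. At most $w'/I$ leaves are pending, and the number of pending atoms never grows from one level to the next. So this part of the answer costs at most
$$2^{\ell+1}+2w'+(T+1)w'/I.$$
We have $\mathbb Ew'\le w$. By (b), a vertex of depth $a<30\log_2p$ lies on a fraction $2^{-a}$ of the players' paths. Hence the expectation of $2^\ell$, counted as zero on failure, is at most $1+w$. This proves the cost bound.

**Compatibility.** Suppose $i$ and $j$ answer each other's bins. By symmetry, assume that the value of $\ell$ for $i$ is at least that for $j$. Then $j$ has taken every point of its own path deeper than this value. Either $i$ lists $j$, or $i$ takes one of these points, a spare point of the leaf of $j$, or a point containing an atom of $j$. Player $j$ has taken all such points. ∎

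### 4.2 Cells and bins

On each side, divide the $n$ players into $q^4$ *groups* of size $M$, indexed by $(a,b)\in\mathbb F_q^2\times\mathbb F_q^2$. For $\alpha\in\mathbb F_q$ and $y\in\mathbb F_q^2$, the *class* $C(\alpha,y)$ is the union of the $q^2$ groups with $a+\alpha b=y$.

Let $f$ be a real function on the groups, and let $\bar f$ be its average over a uniform class. Each nontrivial additive character is constant on the classes with parameter $\alpha$ for at most one $\alpha$. So Parseval's identity gives
$$\mathbb E\bar f^{\,2}\le(\mathbb Ef)^2+\mathbb Ef^2/q. \tag{5}$$

For $x,y\in\mathbb F_q^2$, the *cell* $(x,y)$ consists of the left class $C(y_1,x)$ and the right class $C(x_1,y)$. There are $q^4$ cells, and each player lies in $q^2$ of them.

A left group $(a,b)$ and a right group $(a',b')$ share a cell whenever $b_1b'_1\ne1$, since the equations $x=a+y_1b$ and $y=a'+x_1b'$ are then solvable. So each player shares a cell with all but at most $n/q\le s$ opposite players.

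Each class lies in $q$ cells, on which the *label* $x_2+y_2$ takes every value once. We use the label to divide the class into bins by repeated merging, in the spirit of [INW].

For $0\le l\le\mu$, let $V_l$ be an $\mathbb F_2$-vector space of size $q^2M/p^l$. Identify each class with $V_0$. For each $l\ge1$, fix $p^5$ linear surjections $V_{l-1}\to V_l$ such that every nonzero linear functional on $V_{l-1}$ factors through at most a fraction $p^{-1}+p^{-2}$ of them. Random surjections work, since Hoeffding's inequality bounds the failure probability by $|V_0|e^{-2p}<1$.

Let $f$ be a real function on $V_{l-1}$. Let $F$ be its sum over a uniform fibre of one of these maps, chosen uniformly. Parseval's identity gives
$$\mathbb EF^2\le(p\,\mathbb Ef)^2+(p+1)\mathbb Ef^2. \tag{6}$$

A sequence $\omega=(\omega_1,\dots,\omega_\mu)$ of these maps defines nested partitions of a class. The parts at level $l$ have size $p^l$ and are called *$l$-nodes*. We regard an $l$-node as indexed by its class, by $(\omega_1,\dots,\omega_l)$, and by an element of $V_l$. The $q^2$ nodes of level $\mu$ are the *bins*.

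There are $M^5$ sequences $\omega$, and $M^5$ divides $q$. Assign them equally often to the labels. Both classes of a cell use the sequence assigned to its label. Thus, in a uniform cell, $\omega$ is uniform and independent of the class on a given side.

Give each cell its own copy of the points from Lemma 5.

### 4.3 Beacons

A *beacon* is attached to a set of at most $M$ players on one side, called its *members*. It consists of $Q\le s$ new points, together with a $p$-tuple of these points for each opposite player. It is *jammed* if more than $Q/100$ of its points are blocked. An opposite player is *spoiled* if at least half the entries of its tuple are blocked.

We choose the tuples so that an unjammed beacon with $a$ blocked points always has at most $a$ spoiled players. Random tuples work: a given player is spoiled with probability at most $2^p100^{-p/2}=5^{-p}$, and $\sum_aQ^a(n5^{-p})^{a+1}<1$.

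There are two ways to use an unjammed beacon.

- A member *sounds* it by taking all its unblocked points and listing the spoiled players.
- An opposite player *calls* it by taking the unblocked points of its tuple or, if spoiled, by listing all members.

A player who sounds a beacon and a player who calls it are compatible, even under different blocked sets. Indeed, if the caller is spoiled under neither set, some entry of its tuple is blocked in neither.

The listings caused by spoiling cost at most $2M|W|\le2nIs$ in total. We omit them from the estimates below.

We install two kinds of beacons.

- **Group beacons.** Fix nested $p$-ary partitions of each group, down to singletons. Each part of size at most $M/p^3$ gets a beacon with $s/p$ points.
- **Node beacons.** Each $l$-node with $l\le\mu-10$ gets a beacon with $s/(qp^{5l+1})$ points.

A player belongs to $qp^{5l}$ nodes of level $l$. So all its beacons together have at most $2s$ points. Let $X$ consist of all beacon points and all points of the cells. Then $|X|\le4ns+s^2M^2\le k^{1.1}$.

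To *sweep* a group or a bin, an opposite player uses the corresponding nested partitions. It calls each maximal part with an unjammed beacon, and lists the players lying in no such part. It is then compatible with every member who sounds all its own beacons in these partitions. If $J$ of the beacons are jammed, the cost is at most
$$p^4+p^2J\quad\text{for a group},\qquad p^{11}+p^2J\quad\text{for a bin}. \tag{7}$$

### 4.4 Proof of Proposition 4

Fix $W$ with $|W|\le k\le Is^2$. The mean number of jammed beacons in a group is at most $100p|W|/s^2\le p^2$.

For a class in a cell, let $m_l$ be its number of jammed $l$-nodes divided by $q^2$. This depends only on the class and on $\omega_1,\dots,\omega_l$, and there are $q^3p^{5l}$ such choices on each side. So in a uniform cell, on either side,
$$\mathbb E\sum_lm_l\le100p|W|/s^2\le p^2. \tag{8}$$
Call the class *overloaded* in this cell if $m_l>p^{10}$ for some $l$.

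**The signals.** Members of jammed group beacons get no signal. They form at most a fraction $p^2/p^3=1/p$ of each side.

Every other player sounds its group beacons, and lists the opposite players with which it shares no cell. In each of its cells it then acts as follows.

1. If it lies in a jammed node of this cell, or the opposite class is overloaded, it sweeps every group of the opposite class.
2. Otherwise it sounds its node beacons in this cell and follows Lemma 5. It sweeps each opposite bin against which it fails.

**Compatibility.** Take two opposite players with signals. If they share no cell, they list each other. So consider a common cell.

If either player uses option 1, it sweeps the other's group, and the other has sounded its group beacons. Otherwise both sound their node beacons. Then either one sweeps the other's bin, or both answer and Lemma 5 applies.

**Cost.** Sounding beacons and the initial listings cost $O(s)$ per player. The parameter $w$ of Lemma 5 has mean at most $|W|/s^2\le I$ over the cells. So answers cost $O(Is)$ per player on average. It remains to bound the sweeps.

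Choose a uniform cell and a uniform player in it on a given side. By (8), the condition of option 1 holds with probability at most $2p^{-8}$. Let $f$ be the bound (7) for sweeping a group. Then $\mathbb Ef\le2p^4$ and $f\le3p^2M$, so (5) gives $\mathbb E\bar f^{\,2}\le5p^8$. By Cauchy–Schwarz, the average cost per player of option 1 is at most
$$q^2\cdot q^2\sqrt{2p^{-8}\cdot5p^8}=O(s).$$

Now also choose a uniform opposite bin, and let $J_l$ be its number of jammed $l$-nodes. Condition on its class and on $\omega_1,\dots,\omega_l$. Iterating (6) from level $l$ to level $\mu$ gives
$$\mathbb EJ_l^2\le(1+1/p)^\mu\Big(m_l+m_l^2\sum_{j=l+1}^{\mu}p^{j-\mu}\Big)\le3(m_l+2m_l^2).$$
So the cost (7) of sweeping this bin, counted as zero if its class is overloaded, has $L^2$-norm $O(p^{13})$. The player fails against the bin with probability at most $2Ip^{-30}\le p^{-26}$. Each player meets $s$ opposite bins over all its cells. By Cauchy–Schwarz, these sweeps also cost $O(s)$ per player on average. ∎

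## 5. The lower bound

We now turn the signals into a $k$-uniform family whose covering number is exactly $k$.

### 5.1 More players

Number the players on each side of Proposition 4 by $[n]$. By Markov's inequality, there is an integer $d_0$ with $Is\le d_0=O(Is)$ such that, for every $W$ of size at most $k$, at least half the indices are *good*. This means that both players with that index have signals, of total cost at most $d_0$. Merge these two signals into one signal for the index. Any two merged signals are compatible.

Fix a large even constant $L$ and a large integer constant $C_1$. Put
$$d=Ld_0,\qquad m=C_1d+3(d+1),\qquad v=k-1-3m.$$
Give each new player $i\in[v]$ a collection of $L$ batches, each consisting of $p$ independent uniform entries from $[n]$. With probability $1-o(1)$ the following holds:

> $(*)$ For every $S\subseteq[n]$ with $|S|\le d$, at most $d$ players have $L/2$ or more entries in $S$.

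Indeed, the failure probability is at most $\big(nk(Lpd/n)^{L/2}\big)^d$, and $n/(pd)=k^{\Omega(1)}$.

Given $W$, suppose each batch of $i$ has a good index. Select the first good index of each batch. Let $H_i(W)$ be the union of their point sets and $S$ the union of their lists. Let $D_i(W)$ be the set of players with at least $L/2$ entries in $S$. Under $(*)$, both $H_i(W)$ and $D_i(W)$ have size at most $d$.

These new signals are compatible. If two of them have disjoint point sets, then for each of the $L$ batch positions, one selected index lists the other. So one of the two players lists the other.

### 5.2 Blocks and slots

Partition $[v]$ into three nearly equal parts $P_1,P_2,P_3$. Take the following pairwise disjoint sets:

- *ordinary blocks* $A_1,\dots,A_v$, each of size $k-2m=v+m+1$;
- *special blocks* $Z_1,\dots,Z_{3m}$, with $m$ of each *type* $g\in\{1,2,3\}$.

If $Z_a$ has type $g$, its size is
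$$|Z_a|=k-(a-1)-(v-|P_g|)\ge|P_g|.$$

Inside the ordinary blocks we designate the following pairwise disjoint sets.

- Each $x\in X$ has 31 *copies*, all in a single block indexed by $P_1$. No block receives more than $\sqrt k$ copies.
- Each ordinary block has $\lceil v/d\rceil$ numbered *layers* of $d+1$ points.

There is room for these because $d\ge\sqrt k$. Assign a layer number to each player, using each number at most $d$ times.

For each player $i$ and each block, independently, give the copies in that block distinct uniformly random *tags* from $[C_1d]$. Say that $i$ is *ready* for $W$ if $H_i(W)$ is defined and one can choose 17 copies of each of its points so that all the chosen copies have different tags for $i$.

By Hall's theorem, such a choice exists unless the $31a$ copies of some $a$ points have fewer than $17a$ tags. That requires at least $14a$ repeated tags when the copies are exposed in order. So $i$ is not ready with probability at most
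$$L2^{-p}+\sum_{a=1}^d\binom da2^{31a}\Big(\frac{62a}{C_1d}\Big)^{14a}\le L2^{-p}+\sum_{a=1}^d\Big(\frac a{3d}\Big)^{13a}\le k^{-5}.$$
For fixed $W$, these events are independent over the players. Since $\sum_{a\ge0}|X|^ak^{-4(a+1)}=o(1)$, we can fix all the choices so that $(*)$ holds and
$$\text{for every }W\text{ with }|W|\le k,\text{ at most }|W|\text{ players are not ready.} \tag{9}$$

Each player $i$ now gets $m$ pairwise disjoint *slots*. They play a role similar to the disjoint covers in [FWYZ].

- For each tag, one slot consists of the copies outside $A_i$ having that tag for $i$.
- For each $g\in[3]$ and $y\in[d+1]$, one slot consists of the $y$th point of the layer assigned to $i$ in each block $A_j$ with $j\in P_g\setminus\{i\}$.

Add a new *private point* to each slot of each player. Apart from its private point, a slot lies in the blocks of a single part $P_g$, and has at most one point in each block.

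### 5.3 The family

Take one more point $\infty$. The family $\mathcal F$ has three kinds of edges, all of size $k$.

**Main edges** consist of $\infty$ and one point from every block.

**Ordinary edges** of a player $i\in P_g$ consist of $A_i$, one point from each slot of $i$, and one point from each special block of type $g$. We include such a set only if, for some $W$, it contains at least 16 copies of every point of $H_i(W)$ and meets $A_j$ for every $j\in D_i(W)$.

**Special edges** of a block $Z_a$ of type $g$ consist of $Z_a$, one point from each of $Z_1,\dots,Z_{a-1}$, and a set $Y$ of one of two forms:

- one point from each $A_j$ with $j\notin P_g$;
- a whole slot of some player $i\notin P_g$ that avoids the blocks of $P_g$, together with one point from each $A_j$, $j\notin P_g\cup\{i\}$, that the slot does not meet.

The family is intersecting:

- Main edges share $\infty$, and they meet all other edges, since those contain a block.
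- Two special edges meet in the earlier of their two special blocks.
- Two ordinary edges meet because their signals are compatible and $16+16>31$.
- Consider an ordinary edge of $i$ and a special edge of type $g$. If $i\in P_g$, they meet in the special block. Otherwise $Y$ meets $A_i$ or contains a slot of $i$.

Counting only the main edges,
$$|\mathcal F|\ge(k-2m)^v(k/4)^{3m}\ge k^ke^{-O(m)}=k^k\exp\big(-O(\sqrt{k\log\log k})\big).$$

### 5.4 The covering number

Suppose that $R$ covers $\mathcal F$ and $|R|<k$.

**Case 1: $R$ contains an ordinary block $A_i$,** say with $i\in P_g$. Then $|R\setminus A_i|<2m$, so $R$ contains no other block. To cover the special edges of type $g$, it must meet all $m$ special blocks of that type. Fewer than $m$ points remain, so $R$ misses a slot of $i$.

Choose a type $g'\ne g$ such that this slot avoids the blocks of $P_{g'}$. The set $R$ also misses a special block of type $g'$. This block and the slot extend to a special edge disjoint from $R$, a contradiction.

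**Case 2: $R$ contains no ordinary block.** Let $\Gamma$ be the set of types of the special blocks contained in $R$, and let $P=\bigcup_{g\notin\Gamma}P_g$. Let $R_0$ consist of the points of $R$ that are private or lie in ordinary blocks. We claim that
$$|R_0|<|P|. \tag{10}$$

If $\Gamma$ is empty, then $R$ must contain $\infty$ and meet every special block. Hence $|R_0|\le v-1$.

Otherwise, let $Z_a$ be the first special block contained in $R$, and let $g$ be its type. Then $R$ must meet each of $Z_1,\dots,Z_{a-1}$. It also contains a later block of each type in $\Gamma\setminus\{g\}$. Hence
$$|R_0|\le k-1-|Z_a|-(a-1)-\sum_{g'\in\Gamma\setminus\{g\}}|P_{g'}|=|P|-1.$$
This proves (10).

The *excess* of a set $B$ is $\max(|R\cap B|-1,0)$. Let $E$ be the total excess of the ordinary blocks. By (10), at least $E+1$ players $i\in P$ are *untouched*, meaning that $R$ misses $A_i$ and all the private points of $i$.

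Let $W$ be the set of points of $X$ with at least two copies in $R$. Call a layer number *bad* if the layers with that number have total excess at least $d$. Excess is superadditive on disjoint sets, so
$$|W|+d\cdot\#\{\text{bad layer numbers}\}\le E.$$
By (9), some untouched $i\in P$ is therefore ready for $W$ and has a layer number that is not bad. We build an ordinary edge of $i$ that avoids $R$.

First choose 17 copies of each point of $H_i(W)$, with different tags. For each point, at least 16 of these copies lie outside $R$. Those outside $A_i$ lie in different slots, and we select them.

Next, for each $j\in D_i(W)\setminus\{i\}$, we select a point outside $R$ in the layer of $A_j$ assigned to $i$. We require the positions in $[d+1]$ of these points to be distinct. If this were impossible, Hall's theorem would give $a$ layers, with $1\le a\le d$, each having at least $d+2-a$ points in $R$. Their total excess would be at least $a(d+1-a)\ge d$, making the layer number bad.

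Select the private point in every remaining slot. Finally, since $i\in P$, each special block that the edge must meet has a point outside $R$. Together with $A_i$, these points form an edge disjoint from $R$, a contradiction.

Thus $\tau(\mathcal F)=k$, which completes the proof of Theorem 1. ∎

We have not optimized the constants. It remains open whether $\log(k^k/m(k))/\sqrt{k\log\log k}$ converges.
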